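# Short Kloosterman sums and Walfisz's error terms beyond the exponent 2/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove cancellation in the Kloosterman sum $\sum_{n\le N}e(a\bar n/q)$, for every modulus $q$, as soon as $N\ge\exp((\log q)^{1/2+\varepsilon})$. Karatsuba's method had reached the exponent $2/3$. This gives the asymptotic formula in D. H. Lehmer's parity problem in the same range. The proof allows multiplicative coefficients and also applies to the phase $e(x/n)$. As a consequence,
$$\sum_{n\le x}\varphi(n)=\frac{3}{\pi^2}x^2+O\big(x(\log x)^{1/2+\varepsilon}\big).$$
The same error term holds for the sum-of-divisors function and for lattice points in a four-dimensional ball. This lowers Walfisz's exponent $2/3$ in all three problems.

## 1. Introduction

### 1.1. Known results

Write $e(t)=e^{2\pi it}$, and let $\bar n\in[1,q]$ be the inverse of $n$ modulo $q$. For odd $q$, Lehmer's problem in short intervals asks for the number $\mathcal L(N,q)$ of integers $n\le N$, coprime to $q$, with $n+\bar n$ odd. Shen [Sh] proved that
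$$\mathcal L(N,q)=\frac{\varphi(q)}{2q}N+O\big(N(\log q)^{-\delta}\big)$$
when $q$ is prime, $0<\delta<1/4$ and $q^{1/2}\exp(-(\log q)^{1/2-2\delta})\le N<q$.

The underlying question is how short the sum
$$S=\sum_{n\le N,\ (n,q)=1}e(a\bar n/q),\qquad (a,q)=1,$$
can be while still showing cancellation. For prime $q$ and $N\le \sqrt q$, the method of Karatsuba [Ka], as developed by Bourgain–Garaev [BG1] and Korolev [Ko1], gives
$$S\ll N\,\frac{\log q\,(\log\log q)^2}{(\log N)^{3/2}}.$$
It also gives $S=o(N)$ when $\log N/\big((\log q)^{2/3}(\log\log q)^{1/3}\big)\to\infty$. See [Ko2, end of §3] for both statements, and [Ko3] for a later refinement. For general $q$ and $N>q^c$, Bourgain and Garaev [BG2] proved $S\ll N(\log q)^{-1/2+o(1)}$.

By the Erdős–Turán inequality, these results already give Lehmer's asymptotic formula in the corresponding ranges. To my knowledge, no cancellation was known below $\exp((\log q)^{2/3})$ for prime or general moduli. See [SS, §1.1] for a recent account.

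The same exponent limits Vinogradov's method for the sums $\sum e(x/n)$. Through these sums it enters three classical estimates:
$$
\begin{aligned}
\sum_{n\le x}\sigma(n)&=\frac{\pi^2}{12}x^2+O\big(x(\log x)^{2/3}\big),\\
\#\{\mathbf n\in\mathbb Z^4:|\mathbf n|^2\le x\}&=\frac{\pi^2}{2}x^2+O\big(x(\log x)^{2/3}\big),\\
\sum_{n\le x}\varphi(n)&=\frac{3}{\pi^2}x^2+O\big(x(\log x)^{2/3}(\log\log x)^{1/3}\big).
\end{aligned}
$$
All three are in Walfisz's 1963 book [Wa], the last with $(\log\log x)^{4/3}$. The form stated here is due to Liu [Li]. As far as I know, the exponent $2/3$ has not been lowered in any of them; see [Su] and [BD].

### 1.2. New results

Throughout, $f$ is any multiplicative function with $|f|\le1$. Implied constants depend only on $\varepsilon>0$.

**Theorem 1.** *Let $q\ge1$, $(a,q)=1$, $x\in\mathbb R$ and $2\le N<N'\le 2N$. Put $Q=q(1+|x|/N)$, and suppose that $\log Q\ge(\log N)^{1/2}$. Then*
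$$
\sum_{\substack{N<n\le N'\\(n,q)=1}}f(n)\,e\Big(\frac{a\bar n}{q}+\frac xn\Big)\ll N(\log Q)^{\varepsilon}\Big(\frac{\log Q}{(\log N)^2}+\frac1{\log Q}\Big).
$$

**Corollary 2.** *For $q\ge2$, $(a,q)=1$ and $2\le N\le q^2$,*
$$\sum_{n\le N,\ (n,q)=1}f(n)\,e(a\bar n/q)\ll N\,\frac{(\log q)^{1+\varepsilon}}{(\log N)^2}.$$

**Corollary 3.** *For every odd $q$ and $2\le N<q$,*
$$\mathcal L(N,q)=\frac{\varphi(q)}{2q}N+O\Big(N\,\frac{(\log q)^{1+\varepsilon}}{(\log N)^2}\Big).$$
*In particular, $\mathcal L(N,q)\sim N\varphi(q)/(2q)$ as $q\to\infty$ with $N\ge\exp((\log q)^{1/2+\varepsilon})$.*

**Corollary 4.** *Let $\psi(t)=\{t\}-\frac12$. For $x\ge2$,*
$$\sum_{n\le x}\frac{f(n)}n\,\psi\Big(\frac xn\Big)\ll(\log x)^{1/2+\varepsilon}.$$
*Consequently, each of the three classical error terms above is $O\big(x(\log x)^{1/2+\varepsilon}\big)$.*

The savings are logarithmic. For arbitrary $f$ this is unavoidable, since the values $f(p)$ with $N/2<p\le N$ can be chosen freely. In particular, Corollary 2 is sharp up to the factor $(\log q)^\varepsilon$ when $N$ is a fixed power of $q$.

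### 1.3. The method

Put $K=\log Q/\log N$. Karatsuba's method raises a bilinear form to a power of order $K^2$. It then uses the fact that sums of about $K$ reciprocals take at least about $Q^{1/2}$ values. The surplus over this square-root threshold is only a power of $N$. The saving is therefore $N^{c/K^2}$, which gives the exponent $2/3$.

We obtain a surplus of $\exp((\log Q)^{1-\varepsilon})$ with only slightly more summands. This gives the exponent $1/2$.

If there were no such surplus, additive combinatorics would produce a set $A$ with two properties: many reciprocals are popular differences of $A$, and sums of dilates of $A$ are small (§3). This step uses the Balog–Szemerédi–Gowers theorem as in Bourgain–Gamburd [BGa], and the Katz–Tao calculus of dilates as in [BKT].

The main new step is an entropy argument showing that no such set exists (§4). It was suggested by Flanders' argument on linear spaces of matrices of bounded rank [Fl]. The passage to exponential sums in §§5–6 follows the approach of Karatsuba and Bourgain–Garaev.

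## 2. A large values estimate

### 2.1. Notation and tools

Fix $0<\varepsilon<1/100$, and let $Q$ be large in terms of $\varepsilon$. All $o(\cdot)$ terms refer to $Q\to\infty$. Put
$$L=\log Q,\qquad \lambda=L^\varepsilon,\qquad \Delta=L/\lambda^2,\qquad s=\lceil1/\varepsilon\rceil,\qquad t=\lceil\lambda\rceil .$$
We write $X\lesssim Y$ for $X\le e^{O(\Delta)}Y$, and $X\approx Y$ for $X\lesssim Y\lesssim X$. Also $[n]=\{1,\dots,n\}$, the symbol $\mathbb E$ denotes an average or expectation, and $\|\cdot\|$ is the distance to the nearest integer.

We use three standard facts about finite nonempty subsets of an abelian group; see [TV, Chapters 2 and 6] and [GMR, Theorem 1.2].

* **Ruzsa's triangle inequality.** $|U-V|\,|Z|\le|U-Z|\,|Z-V|$.
* **Plünnecke–Ruzsa.** If $|U+V_i|\le K_i|U|$ for each $i$, then $|V_1+\dots+V_n|\le K_1\cdots K_n|U|$. If $|U-U|\le K|U|$, then the sum of $n$ copies of $U-U$ has size at most $K^{2n}|U|$.
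* **Balog–Szemerédi–Gowers.** Let $E(U)$ count the solutions of $u_1+u_2=u_3+u_4$ in $U$. If $E(U)\ge|U|^3/K$ with $K\ge2$, then some $V\subset U$ has $|V|\ge K^{-O(1)}|U|$ and $|V-V|\le K^{O(1)}|V|$.

### 2.2. The estimate

Let $P_0,\dots,P_s$ be integers with
$$\exp(\lambda^8)\le P_0,\qquad P_0^5\le P_1\le\dots\le P_s\le\exp(L/\lambda^4).\tag{2.1}$$
Put
$$m=\log P_0,\qquad h=m/\lambda^4,\qquad k=\lceil L/h\rceil .$$
For $0\le\nu\le s$, let $\mathcal P_\nu$ be a set of at least $P_\nu/L$ primes in $(P_\nu,2P_\nu]$. Write $\mathcal P=\mathcal P_1\times\dots\times\mathcal P_s$, and $\langle\mathbf p\rangle=p_1\cdots p_s$ for $\mathbf p\in\mathcal P$. Let $b$ be an integer not divisible by any prime in $\mathcal P_0$.

**Proposition 5.** *Let $|\alpha(y,\mathbf p)|\le1$. There are at most $Q^{1/2}e^{-\Delta/2}$ integers $r$ with $|r|\le Q\exp(L/\lambda^3)$ and*
$$\Big|\mathbb E_{y\in\mathcal P_0,\ \mathbf p\in\mathcal P}\ \alpha(y,\mathbf p)\,e\Big(\frac{rb}{y\langle\mathbf p\rangle}\Big)\Big|\ge\exp(-m/\lambda^7).$$

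Choose a prime $\ell$ between $Q\exp(2L/\lambda^3)$ and twice this number, so that $\log\ell=L+o(\Delta)$. Let $G=\ell^{-1}\mathbb Z/\mathbb Z$, a one-dimensional vector space over $\mathbb F_\ell$. For $U\subset G$, the notation $uU$ always means the dilate $\{uw:w\in U\}$.

Let $\mathcal Y=\mathcal P_0\cup(-\mathcal P_0)$. For $(y,\mathbf p)\in\mathcal Y\times\mathcal P$, choose $z(y,\mathbf p)\in G$ with
$$\Big\|z(y,\mathbf p)-\frac b{y\langle\mathbf p\rangle}\Big\|\le\frac1\ell,\qquad z(-y,\mathbf p)=-z(y,\mathbf p).\tag{2.2}$$
Let $\rho$ be the law of $z(y,\mathbf p)$ for uniform $(y,\mathbf p)$. It is symmetric, so $\hat\rho(r)=\sum_w\rho(w)e(rw)$ is real. In §§3–4 we prove that
$$\sum_{r\bmod\ell}\hat\rho(r)^{4k}\le\ell^{1/2}e^{-\Delta}.\tag{2.3}$$

*Proof of Proposition 5 from (2.3).* Extend $\alpha$ by zero to negative $y$, and put
$$S(r)=\mathbb E_{y\in\mathcal Y,\,\mathbf p\in\mathcal P}\ \alpha(y,\mathbf p)\,e(rz(y,\mathbf p)).$$
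By orthogonality, $\sum_{r\bmod \ell}|S(r)|^{4k}$ is at most the left side of (2.3). The integers being counted are distinct modulo $\ell$. By (2.2), each has $|S(r)|\ge\exp(-2m/\lambda^7)$. Their number is therefore at most $\ell^{1/2}\exp(-\Delta+8km/\lambda^7)$. Since $km/\lambda^7\le2L/\lambda^3=o(\Delta)$, the result follows. ∎

## 3. A large moment gives a structured set

For nonempty $A\subset G$, put
$$\omega(y,\mathbf p)=\frac{|A\cap(A-z(y,\mathbf p))|}{|A|}.$$

**Proposition 6.** *If (2.3) fails, there is a nonempty $A\subset G$ such that:*

* **(A1)** *$\mathbb E_{y\in\mathcal Y,\,\mathbf p\in\mathcal P}\ \omega(y,\mathbf p)\ge e^{-3h}$;*
* **(A2)** *$|u_1A+\dots+u_nA|\le\ell^{0.6}$ for all $n\le2st$ and all integers $|u_i|\le P_s^{s+3}$.*

*Proof.* Norms $\|\cdot\|_2$ are taken with respect to counting measure.

**Step 1: the square-root bound.** Let $k_0$ be the largest even integer with $(2P_0)^{2k_0}\le\ell e^{-\Delta}$. Then $k_0\le L/m\le k$ and $(2P_0)^{k_0}\approx\ell^{1/2}$. For fixed $\mathbf p$, let $\rho_{\mathbf p}$ be the law of $z(y,\mathbf p)$ with $y$ uniform in $\mathcal Y$. We claim that
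$$\|\rho_{\mathbf p}^{*k_0}\|_2^2\lesssim\ell^{-1/2},\qquad\|\rho^{*k}\|_2^2\lesssim\ell^{-1/2}.\tag{3.1}$$

Suppose that $\sum_{i\le k_0}z(y_i,\mathbf p)=\sum_{i\le k_0}z(y_i',\mathbf p)$ with all $y_i,y_i'\in\mathcal P_0$. Then
$$\Big\|b\sum_i\Big(\frac1{y_i}-\frac1{y_i'}\Big)\Big\|\le\frac{2k_0\langle\mathbf p\rangle}{\ell}<(2P_0)^{-2k_0}.$$
So the rational number on the left is an integer. The primes involved exceed $k_0$ and do not divide $b$, so the two multisets of primes coincide. The collision probability is thus at most $k_0!/|\mathcal P_0|^{k_0}\lesssim\ell^{-1/2}$.

Allowing $y\in\mathcal Y$ replaces the Fourier transform by its real part, so Parseval's identity gives the first bound in (3.1). The second follows from $\hat\rho^{2k}\le\hat\rho^{2k_0}\le\mathbb E_{\mathbf p}\,\hat\rho_{\mathbf p}^{2k_0}$.

**Step 2: small doubling.** Put $\tau=\rho^{*k}$. The failure of (2.3) gives $\|\tau*\tau\|_2^2\gtrsim\ell^{-1/2}$. Split $\tau$ into $O(L)$ dyadic level sets and a remainder of total mass $O(1/\ell)$. By the triangle inequality for the $L^4$ norm of the Fourier transform, some level set $B_0=\{\gamma<\tau\le2\gamma\}$ satisfies
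$$\ell^{-1/2}\lesssim\gamma^4E(B_0)\le(\gamma|B_0|)^2\cdot\gamma^2|B_0|.$$
On the other hand $\gamma|B_0|\le1$, and $\gamma^2|B_0|\lesssim\ell^{-1/2}$ by (3.1). Hence $\gamma|B_0|\approx1$, $|B_0|\approx\ell^{1/2}$ and $E(B_0)\approx|B_0|^3$. Balog–Szemerédi–Gowers gives a set $B\subset B_0$ with
$$\tau(B)\gtrsim1,\qquad|B|\approx|B-B|\approx\ell^{1/2}.$$

**Step 3: proof of (A1).** For $0\le j\le k$, let
$$C_j=\Big\{w\in G:\rho^{*(k-j)}(B-w)\ge\frac{\tau(B)}{2k+2}\Big\},$$
and put $C=\bigcup_jC_j$. Note that $C\supset C_k=B$.

A maximal family of points $w\in C_j$ with pairwise disjoint sets $B-w$ has $\lesssim1$ members. So $C$ is covered by $\lesssim1$ translates of $B-B$. By Plünnecke–Ruzsa, the symmetric set $D=C-C$ satisfies
$$|D|\approx|D+D|\approx\ell^{1/2}.\tag{3.2}$$

Run the random walk with step law $\rho$ from $0$. For each $j$, the probability that it is outside $C_j$ at time $j$ and in $B$ at time $k$ is at most $\tau(B)/(2k+2)$. So it lies in $C$ at all times $0,\dots,k$ with probability at least $\tau(B)/2$. The symmetric nonnegative matrix $(\rho(w-w'))_{w,w'\in C}$ therefore has operator norm at least
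$$\big(\tau(B)/(2\ell^{1/2})\big)^{1/k}\ge e^{-L/k}\ge e^{-h}.$$
Thus there is a function $F\ge0$, supported on $C$, with $\|F\|_2=1$ and $\sum\rho(w-w')F(w)F(w')\ge e^{-h}$. Since $\sum\rho(w-w')\max(F(w),F(w'))^2\le2$, Cauchy–Schwarz gives
$$\sum_{w,w'}\rho(w-w')\min(F(w),F(w'))^2\ge\tfrac12e^{-2h}\sum_wF(w)^2 .$$
Write both sides as integrals over the level sets $\{F^2>u\}$. Some nonempty level set $A\subset C$ then has $\sum_{w,w'\in A}\rho(w-w')\ge\frac12e^{-2h}|A|$. This proves (A1).

**Step 4: many good dilates.** For $u\in\mathbb F_\ell$, put $\kappa(u)=\log(|D+uD|/|D|)$.

Fix $p_1,\dots,p_{s-1}$ so that the average of $\omega$ over $y$ and $p_s$ is at least $e^{-3h}$. Suppress these fixed primes from the notation. By Cauchy–Schwarz, $\mathbb E_{p,p'\in\mathcal P_s}\mathbb E_y\,\omega(y,p)\omega(y,p')\ge e^{-6h}$. So there are a prime $p'$ and a set $\mathcal R\subset\mathcal P_s$ with $|\mathcal R|\ge\frac12e^{-6h}|\mathcal P_s|\ge P_s^{0.9}$ such that
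$$\mathbb E_y\,\omega(y,p)\omega(y,p')\ge\tfrac12e^{-6h}\qquad(p\in\mathcal R).$$

Fix $p\in\mathcal R$. Consider the walk on $G^2$ with steps $(z(y,p),z(y,p'))$, started uniformly on $A\times A$. Its transition matrix restricted to $A\times A$ is symmetric, with average row sum at least $\frac12e^{-6h}$. Since $k_0$ is even, the spectral theorem and Jensen's inequality show that the walk stays in $A\times A$ for $k_0$ steps with probability at least $(\frac12e^{-6h})^{k_0}\gtrsim1$. In that event both
$$X=\sum_{i\le k_0}z(y_i,p)\qquad\text{and}\qquad X'=\sum_{i\le k_0}z(y_i,p')$$
lie in $D$.

By (2.2), $\|pX-p'X'\|\le4k_0P_s/\ell$, so $pX-p'X'$ takes $\lesssim1$ values. Hence, for some $c\in G$, the set $Z=pD\cap(c+p'D)$ contains $pX$ with probability $\gtrsim1$. Cauchy–Schwarz and (3.1) give $|Z|\gtrsim\ell^{1/2}$. By Ruzsa's triangle inequality and (3.2),
$$|pD-p'D|\le|D-D|^2/|Z|\lesssim|D|.$$
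Thus $\kappa(p/p')\ll\Delta$ for every $p\in\mathcal R$.

**Step 5: proof of (A2).** We have $\kappa(-u)=\kappa(u)$, and $\kappa(u^{-1})=\kappa(u)$ for $u\ne0$. The triangle and Plünnecke–Ruzsa inequalities give, respectively,
$$\kappa(uv)\le\kappa(u)+\kappa(v),\qquad\kappa(u+v)\le\kappa(1)+\kappa(u)+\kappa(v).$$
Also $\kappa(1)\ll\Delta$ by (3.2).

Let $g$ be an integer with $1\le g\le P_s^{1/2}$. Since $|\mathcal R|^2>4P_s^{3/2}$, there is a solution of $r_1+gr_2=r_3+gr_4$ in $\mathcal R$ with $r_2\ne r_4$. Then
$$g=\frac{r_1/p'-r_3/p'}{r_4/p'-r_2/p'},$$
so $\kappa(g)\ll\Delta$. Expanding in base $\lfloor P_s^{1/2}\rfloor$ gives $\kappa(u)\ll\Delta$ for all integers $|u|\le P_s^{s+3}$.

Finally, $A$ lies in a translate of $D$. By Plünnecke–Ruzsa, the sumset in (A2) has size at most $|D|e^{O(t\Delta)}=\ell^{1/2+o(1)}$. ∎

## 4. No such set exists

**Proposition 7.** *No nonempty $A\subset G$ satisfies both (A1) and (A2).*

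Together with Proposition 6, this proves (2.3), and hence Proposition 5.

The idea is to add up many terms $z(y_j,\mathbf p_j)$ whose primes $p_{j,\nu}$ lie in progressions with a common difference $g$. There are so many terms that a partial sum says little about the last $y_j$. A partial fraction identity expresses a fixed multiple of $g$ times the earlier terms through a few dilates of $A$. Property (A1) lets us do this using elements of $A$ that reveal almost nothing about $g$. We then get a small set with many differences $gdb(1/y-1/y')$ for a fixed $d$, which Fourier analysis rules out.

*Proof.* Suppose that $A$ exists. Let $H$ denote Shannon entropy. We use the following fact.

> **(E)** Let $X$ be uniform on a subset of density at least $e^{-\eta}$ in a product of finite sets. Let $X_1,X_2$ be disjoint groups of coordinates, and let $\mathcal X_1$ be the product of the factors belonging to $X_1$. Then $H(X_1\mid X_2)\ge\log|\mathcal X_1|-\eta$.

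Indeed, $H(X_1\mid X_2)$ is at least $H(X)$ minus the entropy of all the coordinates outside $X_1$.

**Step 1: configurations.** Given $\mathbf p^*\in\mathcal P$, let $\mathbf p^{(\nu)}$ denote $\mathbf p$ with $p_\nu$ replaced by $p^*_\nu$. We can fix $\mathbf p^*$ so that
$$\mathbb E_{y,\mathbf p}\prod_{\nu=1}^s\omega(y,\mathbf p)\,\omega(y,\mathbf p^{(\nu)})\ge e^{-O(h)}.\tag{4.1}$$
To see this, let $\omega_\nu$ be the average of $\omega$ over $p_\nu$, and put $\gamma=e^{-3h}$. The mean of the left side over $\mathbf p^*$ is $\mathbb E\,\omega^s\omega_1\cdots\omega_s$. The points where some $\omega_\nu<\gamma/(2s)$ contribute at most $\gamma/2$ to $\mathbb E\,\omega$. By (A1) and Jensen's inequality, the mean is at least $(\gamma/(2s))^s(\gamma/2)^s$.

Put $\Gamma=P_0^4$ and $I=\lfloor\exp(m/\lambda^2)\rfloor$. A *configuration* $\xi$ consists of $g\in[\Gamma]$, $y\in\mathcal Y$ and, for each $1\le\nu\le s$, elements
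$$c_\nu\in[2P_\nu],\qquad i_\nu\in[I],\qquad w_\nu^-,w_\nu^+\in A\times A,$$
subject to
$$p_\nu:=c_\nu+i_\nu g\in\mathcal P_\nu,\qquad w_\nu^+-w_\nu^-=\big(z(y,\mathbf p),\,z(y,\mathbf p^{(\nu)})\big).\tag{4.2}$$

Since $I\Gamma\le P_\nu$, every choice of $g,i_\nu,p_\nu$ gives an admissible $c_\nu$. So, in a uniformly random configuration, $g$ is uniform on $[\Gamma]$ and independent of $\mathbf p$.

A configuration is determined by the coordinates $g,y,(c_\nu,i_\nu,w_\nu^-)_{\nu}$. By (4.1), configurations have density at least $(2L)^{-s}e^{-O(h)}$ in the corresponding product set. The same holds with $w^+$ in place of $w^-$. Thus (E) applies in both coordinate systems, with
$$\eta=O(h)=O(m/\lambda^4).$$

For $0\le\nu\le s$, put
$$\pi_\nu^\pm(\xi)=(g;\ c_1,\dots,c_s;\ i_1,\dots,i_\nu;\ w_1^\pm,\dots,w_\nu^\pm).$$
Changing $y$ to $-y$ and exchanging each $w^-$ with its $w^+$ is an involution on configurations. Hence $\pi^-_\nu(\xi)$ and $\pi^+_\nu(\xi)$ have the same law when $\xi$ is uniform.

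**Step 2: a Markov chain.** Let $T=t^s\ge L$. For $0\le\nu\le s$, divide $\{0,\dots,T-1\}$ into consecutive intervals of length $t^{s-\nu}$. Call these the *blocks of level $\nu$*. For $1\le j<T$, let $\nu(j)$ be the largest level at which $j-1$ and $j$ lie in the same block.

Let $\xi_0$ be a uniform configuration. Given $\xi_0,\dots,\xi_{j-1}$, choose $\xi_j$ uniformly subject to
$$\pi^-_{\nu(j)}(\xi_j)=\pi^+_{\nu(j)}(\xi_{j-1}).\tag{4.3}$$
By Step 1 this is well defined, and each $\xi_j$ is uniform. The reversed chain has the same description: given $\xi_j,\xi_{j+1},\dots$, the configuration $\xi_{j-1}$ is uniform subject to (4.3). Write $y_j$ and $\mathbf p_j=(p_{j,1},\dots,p_{j,s})$ for the corresponding data of $\xi_j$.

The values $g,c_1,\dots,c_s$ are constant along the chain. On a block $v$ of level $\nu\ge1$, the index $i_\nu$ has a constant value $i(v)$. Let $w^-(v)$ be the value of $w_\nu^-$ at the first time in $v$. Let $w^+(v)$ be the value of $w_\nu^+$ at the last time in $v$. Telescoping (4.2) with (4.3) gives
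$$w^+(v)-w^-(v)=\sum_{j\in v}\big(z(y_j,\mathbf p_j),\,z(y_j,\mathbf p_j^{(\nu)})\big).\tag{4.4}$$

Let $\mathcal F$ be the random variable consisting of $g,c_1,\dots,c_s$ and the pairs $(i(v),w^-(v))$ for all blocks $v$ of positive level. It determines every $\mathbf p_j$. Together with $y_0,\dots,y_{T-1}$, it determines the whole chain.

**Step 3: a partial sum says little about its last term.** At time $j$ the newly chosen coordinates are $y_j$ and the pairs $(i(v),w^-(v))$ for blocks starting at $j$. At time $0$ they also include $g,c_1,\dots,c_s$. By (E), their entropy given the past is within $\eta$ of the logarithm of the size of their product set. Sum over $j$, and subtract the trivial upper bound for $H(\mathcal F)$. This gives
$$H(y_0,\dots,y_{T-1}\mid\mathcal F)\ge T(\log|\mathcal Y|-\eta).$$

Put $\Omega_j=\sum_{j'\le j}z(y_{j'},\mathbf p_{j'})\in G$. Conditioning further on $\Omega_{T-1}$ costs at most $\log\ell\le2T$. Also, $\Omega_j$ is determined by $\mathcal F,\Omega_{T-1},y_{j+1},\dots,y_{T-1}$. The chain rule in reverse order therefore gives
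$$\sum_{j<T}H(y_j\mid\mathcal F,\Omega_j)\ge T(\log|\mathcal Y|-\eta-2).$$
From now on, fix $j$ with
$$H(y_j\mid\mathcal F,\Omega_j)\ge\log|\mathcal Y|-\eta-2.\tag{4.5}$$

**Step 4: the earlier blocks hide $g$.** Let $\mathcal V$ be the set of blocks that lie to the left of $j$ and whose parent block contains $j$. These blocks partition $\{0,\dots,j-1\}$, and $|\mathcal V|\le st$. For $v\in\mathcal V$ of level $\nu$, put $d_v=i(v)-i_\nu(\xi_j)$. Then
$$p_{j',\nu}-p_{j,\nu}=d_v\,g\qquad(j'\in v).\tag{4.6}$$

Let $j'$ be the last time in $v$, so that $\nu(j'+1)=\nu-1$. Apply (E) to the reversed chain, in the $w^+$ coordinates. We obtain
$$
\begin{aligned}
H(i(v)\mid\xi_{j'+1},\dots,\xi_j)&\ge\log I-\eta,\\
H(w^+(v)\mid\xi_{j'+1},\dots,\xi_j)&\ge\log|A|^2-\eta.
\end{aligned}\tag{4.7}
$$

Since $H(i(v)\mid\xi_j)\le\log2+\mathbb P(d_v\ne0)\log I$, the first bound gives $\mathbb P(d_v=0)\ll\lambda^{-2}$. So all the $d_v$ are nonzero with probability $1-O(1/\lambda)$.

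Put $\mathbf w=(w^+(v))_{v\in\mathcal V}$. Apply the second bound in (4.7) to the blocks from right to left. The chain rule gives $H(\mathbf w\mid\xi_j)\ge|\mathcal V|(\log|A|^2-\eta)$. Therefore
$$H(g\mid\mathbf p_j,\mathbf w)=H(g\mid\mathbf p_j)+H(\mathbf w\mid g,\mathbf p_j)-H(\mathbf w\mid\mathbf p_j)\ge\log\Gamma-st\eta .$$
Let $\theta=(\mathbf p_j,(d_v)_{v\in\mathcal V})$, which is a function of $\mathcal F$. The tuple $(d_v)$ has entropy at most $st\log(2I)\ll m/\lambda$. Hence
$$H(g\mid\theta,\mathbf w)\ge\log\Gamma-O(m/\lambda).\tag{4.8}$$

The entropy deficits in (4.5) and (4.8) are averages, over the values of $\theta$, of nonnegative quantities. By Markov's inequality, we can condition on a value of $\theta$ for which all $d_v\ne0$ and
$$H(g\mid\mathbf w)\ge\log\Gamma-o(m),\qquad H(y_j\mid\mathcal F,\Omega_j)\ge\log|\mathcal Y|-o(m).\tag{4.9}$$
We work under this conditioning for the rest of the proof. Thus $\mathbf p_j$ and the $d_v$ are now constants.

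**Step 5: partial fractions.** Put $d=\prod_vd_v$. Then $0<|d|\le I^{st}\le P_0$. For $v\in\mathcal V$ of level $\nu$, define a linear form on $G^2$ by
$$\Lambda_v(w,\tilde w)=\langle\mathbf p_j\rangle\,\frac d{d_v}\,\big(p_\nu^*\,\tilde w-p_{j,\nu}\,w\big).$$
Its coefficients are fixed integers of absolute value at most $P_s^{s+3}$.

For $j'\in v$, equation (4.6) gives the exact identity
$$p_\nu^*\,\frac{b}{y_{j'}\langle\mathbf p_{j'}^{(\nu)}\rangle}-p_{j,\nu}\,\frac{b}{y_{j'}\langle\mathbf p_{j'}\rangle}=d_v\,g\,\frac{b}{y_{j'}\langle\mathbf p_{j'}\rangle}.$$
Multiply by the integer $\langle\mathbf p_j\rangle d/d_v$, and sum over $j'\in v$ and $v\in\mathcal V$. Using (2.2) and (4.4), we obtain
$$\sum_{v\in\mathcal V}\Lambda_v\big(w^+(v)-w^-(v)\big)\equiv\langle\mathbf p_j\rangle\,gd\,\Omega_j-\frac{gdb}{y_j}+O\Big(\frac{TP_s^{O(1)}}{\ell}\Big)\pmod1 .$$
The error is at most $\ell^{-1+o(1)}$.

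Let $R=\lfloor\ell^{0.9}\rfloor$. Let $W$ be $\sum_v\Lambda_v(w^+(v))$, rounded by a fixed rule to a nearest point of $R^{-1}\mathbb Z/\mathbb Z$. Then $W$ is a function of $\mathbf w$, and by (A2) it takes at most $\ell^{0.6}$ values. Moreover,
$$\Big\|W+\frac{gdb}{y_j}-\Phi\Big\|\le\frac1R,\qquad\text{where}\quad\Phi=\langle\mathbf p_j\rangle\,gd\,\Omega_j+\sum_v\Lambda_v(w^-(v)).$$
Both $\Phi$ and $g$ are functions of $(\mathcal F,\Omega_j)$.

Let $(W,y)$ and $(W',y')$ be conditionally independent copies of $(W,y_j)$ given $(\mathcal F,\Omega_j)$. Then
$$\Big\|W'-W-gdb\Big(\frac1y-\frac1{y'}\Big)\Big\|\le\frac2R.\tag{4.10}$$
By (4.9) and conditional independence,
$$H(g,y'\mid W)\ge H(g\mid W)+H(y'\mid\mathcal F,\Omega_j)\ge\log(\Gamma|\mathcal Y|)-o(m).\tag{4.11}$$

Let $\mathcal E$ be the event $|y|\ne|y'|$. We have
$$\log|\mathcal Y|-o(m)\le H(y'\mid y)\le2\log2+\mathbb P(\mathcal E)\log|\mathcal Y|.$$
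Since $\log|\mathcal Y|\sim m$, it follows that $\mathbb P(\mathcal E)=1-o(1)$.

Now condition on $\mathcal E$. Revealing whether $\mathcal E$ holds costs at most $\log2$, and the pair $(g,y')$ always has entropy at most $\log(\Gamma|\mathcal Y|)$. So the final lower bound in (4.11) persists. Since $\mathcal E$ is symmetric, $W$ and $W'$ still have the same law.

**Step 6: the contradiction.** Put $F(w)=\mathbb P(W=w)^{1/2}$ for $w\in R^{-1}\mathbb Z/\mathbb Z$. Let $\mathcal Z$ be the set of triples $(g,y,y')\in[\Gamma]\times\mathcal Y^2$ with $|y|\ne|y'|$. Define
$$\Sigma=\sum_{(g,y,y')\in\mathcal Z}\ \ \sum_{\substack{w,w'\\ \|w'-w-gdb(1/y-1/y')\|\le2/R}}F(w)F(w').$$

Let $\varpi$ be the joint mass function of $(W,W',g,y,y')$. By (4.10), its support lies in the range of summation. Jensen's inequality and (4.11) give
$$\Sigma\ge\mathbb E\,\frac{F(W)F(W')}{\varpi(W,W',g,y,y')}\ge\exp\big(H(W,W',g,y,y')-H(W)\big)\ge\Gamma P_0^{1-o(1)}.\tag{4.12}$$

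For an upper bound, put $R_1=\lfloor R/4\rfloor$. The function $|R_1^{-1}\sum_{r=1}^{R_1}e(r\beta)|^2$ is at least $4/\pi^2$ when $\|\beta\|\le2/R$. Its Fourier coefficients lie in $[0,1/R_1]$ and are supported on $|r|<R_1$. Thus
$$\Sigma\ll\frac1R\sum_{|r|<R_1}|\hat F(r)|^2\,\Big|\sum_{(g,y,y')\in\mathcal Z}e\Big(rgdb\Big(\frac1y-\frac1{y'}\Big)\Big)\Big|.$$

By Cauchy–Schwarz, $|\hat F(0)|^2\le\ell^{0.6}$. So $r=0$ contributes $\ll\ell^{-0.3}\,\Gamma|\mathcal Y|^2\ll\Gamma$.

Let $r\ne0$. The distinct primes $|y|$ and $|y'|$ do not divide $db$. So $rdb(1/y-1/y')$ is an integer only if both primes divide $r$, which happens for $O(L^2)$ pairs. For every other pair, the geometric sum over $g$ has absolute value at most $|yy'|\le4P_0^2$. The sum over $\mathcal Z$ is therefore $\ll\Gamma L^2+P_0^4\ll\Gamma L^2$.

By Parseval's identity, $\sum_{|r|<R_1}|\hat F(r)|^2\le R$. We conclude that $\Sigma\ll\Gamma L^2$. This contradicts (4.12), because $P_0\ge\exp(L^{8\varepsilon})$. ∎

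## 5. A multilinear estimate

Keep the notation of §2. For $(n,q)=1$, put $K(n)=e(a\bar n/q+x/n)$, where $(a,q)=1$ and $x\in\mathbb R$.

**Proposition 8.** *Let $\mathcal M$ be a set of at least $M/L^3$ primes in $(M,2M]$. Suppose that no prime in $\mathcal M,\mathcal P_0,\dots,\mathcal P_s$ divides $q$, and that*
$$M\ge P_0,\qquad m\log M\ge L\lambda^8,\qquad\frac Q2\le q\Big(1+\frac{|x|}M\Big)\le Q\exp\Big(\frac{L}{2\lambda^3}\Big).\tag{5.1}$$
*Then, for all coefficients with $|\alpha|,|\beta|\le1$,*
$$\big|\mathbb E_{u\in\mathcal M}\,\mathbb E_{y\in\mathcal P_0,\,\mathbf p\in\mathcal P}\ \beta(u)\,\alpha(y,\mathbf p)\,K(uy\langle\mathbf p\rangle)\big|\le e^{-\lambda/4}.$$

*Proof.* Suppose not, and write $n=y\langle\mathbf p\rangle$. Let $k_1$ be the least positive integer with $M^{k_1}\ge Q^{1/2}$. By (5.1), $k_1\le2m/\lambda^8$. Put
$$\delta=e^{-k_1\lambda/4}\ge\exp\big(-m/(2\lambda^7)\big).$$
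By Hölder's inequality, there are coefficients $\alpha'$ of modulus one with
$$\mathbb E_{\mathbf u\in\mathcal M^{k_1}}\Big|\mathbb E_{y,\mathbf p}\,\alpha'(y,\mathbf p)\prod_{i\le k_1}K(u_in)\Big|\ge\delta.\tag{5.2}$$

Choose $b$ with $bq\equiv1$ modulo every $n$ that occurs. Then
$$\frac bn+\frac{\bar n}q\equiv\frac1{qn}\pmod1.$$
For a tuple $\mathbf u$, write $\sum_i1/u_i=c/d$ with $d=\prod_iu_i$. Choose an integer $r=r(\mathbf u)$ with
$$r\equiv-ac\bar d\pmod q,\qquad|r-qxc/d|\le q/2 .$$
Then $\prod_iK(u_in)=e(rb/n)+O(1/n)$. Also $|r|\le Q\exp(L/\lambda^3)$ by (5.1).

The error $O(1/n)$ is $o(\delta)$. So is the proportion of tuples with a repeated entry, which is at most $k_1^2L^3/M$. By (5.2), at least a proportion $\delta/3$ of all tuples have distinct entries and satisfy
$$\big|\mathbb E_{y,\mathbf p}\,\alpha'(y,\mathbf p)\,e(r(\mathbf u)b/n)\big|\ge\delta/3\ge\exp(-m/\lambda^7).\tag{5.3}$$

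Fix a tuple $\mathbf u$ with distinct entries, so that $(c,d)=1$. We count the tuples $\mathbf u'$ with $r(\mathbf u')=r(\mathbf u)$. Such a tuple satisfies
$$q\mid cd'-c'd,\qquad|x|\,\Big|\frac cd-\frac{c'}{d'}\Big|\le1,\qquad M\,\Big|\frac cd-\frac{c'}{d'}\Big|\le k_1 .$$
Hence $(cd'-c'd)/q$ is an integer of absolute value at most
$$\frac{(k_1+1)(2M)^{2k_1}}{q(M+|x|)}\le L^{O(k_1)}\frac{M^{2k_1-1}}Q .$$
Its value determines $d'$ modulo $d$. Since $d'\le2^{k_1}d$, this leaves at most $2^{k_1}$ choices of $d'$. Each $d'$ comes from at most $k_1!$ tuples. So the proportion of tuples with this value of $r$ is at most
$$L^{O(k_1)}\big(M^{-k_1}+M^{k_1-1}/Q\big)\le L^{O(k_1)}Q^{-1/2}.$$

It follows that (5.3) holds for at least $\delta L^{-O(k_1)}Q^{1/2}\ge e^{-m}Q^{1/2}$ distinct integers $r$. Since $m=o(\Delta)$, this contradicts Proposition 5. ∎

## 6. Proof of Theorem 1

We may assume that $Q$ is large, since otherwise $N$ is bounded. Note that $\log N\le L^2$. Put
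$$\vartheta=\lambda^{14}\max\Big(\frac L{(\log N)^2},\frac1L\Big).$$
We prove the bound $O(N\lambda\vartheta)$, which suffices after rescaling $\varepsilon$. We may assume that $\vartheta\le1/\lambda$. Define $Z_0<Z_1<Z_2$ by
$$\log Z_0=\lambda^{10}\max\Big(1,\frac L{\log N}\Big),\qquad\log Z_1=\frac{\min(L,\log N)}{\lambda^4},\qquad\log Z_2=\frac{\log N}\lambda .$$
Then $\log Z_0/\log Z_1=\vartheta$ and $\log Z_0\log Z_2\ge L\lambda^9$. We regard the terms with $(n,q)>1$ as present in the sum, with value zero.

**Typical integers.** Call $n$ *typical* if it has prime factors $y,p_1,\dots,p_s,u$ with
$$Z_0<y,\qquad y^6<p_1<\dots<p_s\le Z_1,\qquad u>2Z_2.\tag{6.1}$$
We show that all but $O(N\lambda\vartheta)$ integers $n\le2N$ are typical.

For $2\le Y\le X$, the number of integers up to $X$ with no prime factor above $Y$ is $\ll X\exp(-\log X/(2\log Y))$ [Te, Theorem III.5.1]. So $u$ exists for all but $O(Ne^{-\lambda/4})$ integers.

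Next consider the $O(\log L)$ ranges $(Z_0^{6^i},Z_0^{6^{i+1}}]$, $i\ge0$, that are contained in $(Z_0,Z_1]$. Suppose that $n$ has prime factors in at least $s+2$ of them. Take $y$ from the lowest such range, skip the next one, and take $p_1,\dots,p_s$ from the others. These primes satisfy (6.1).

For any set $\mathcal S$ of primes up to $X$, the upper bound sieve [HR, Theorem 2.2] shows that $\ll X\prod_{p\in\mathcal S}(1-1/p)$ integers up to $X$ have no prime factor in $\mathcal S$. Together with Mertens' theorem, this shows that $\ll(\log L)^{s+1}N\vartheta$ integers $n\le2N$ have prime factors in at most $s+1$ of the ranges. This proves the claim.

**Separation of variables.** Divide $(Z_0,\infty)$ into consecutive *cells* of the form $(Y,(1+L^{-3})Y]$. Call $n$ *regular* if no cell contains two of its prime factors, counted with multiplicity. The number of irregular $n\le2N$ is
$$\ll\sum_{Z_0<p\le2N}\frac N{p^2}\Big(\frac p{L^3}+1\Big)\ll\frac NL.$$

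Call two regular integers equivalent if they have the same $Z_0$-smooth part and their other prime factors occupy the same cells. In an equivalence class, these other primes range independently over their cells.

An integer $n\le2N$ has $O(L^2)$ prime factors, so any two members of its class have ratio $1+O(1/L)$. Hence only $O(N/L)$ integers in $(N,N']$ belong to classes not contained in $(N,N']$.

It remains to treat a class that is contained in $(N,N']$ and contains a typical integer. Let $P_0,\dots,P_s,M$ be the integer parts of the left endpoints of the cells containing the primes in (6.1). These numbers satisfy (2.1) and the first two conditions in (5.1).

Let $\mathcal P_0,\dots,\mathcal P_s,\mathcal M$ consist of all primes not dividing $q$ in the corresponding dyadic intervals. These sets have the required sizes, since $q$ has $O(L)$ prime factors and $\log M\le2L^2$.

Write the members of the class as $n=n'uy\langle\mathbf p\rangle$, where $u,y,p_1,\dots,p_s$ run over the primes in the chosen cells. Fix $n'$, which we may assume is coprime to $q$. Then
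$$f(n)=f(n')f(u)f(y)f(p_1)\cdots f(p_s).$$
The phase is $K(uy\langle\mathbf p\rangle)$, with $(a,x)$ replaced by $(a\overline{n'},x/n')$. We have
$$\frac{N}{2(2P_s)^{s+1}}\le n'M\le2N,$$
so the last condition in (5.1) holds for $x/n'$.

Apply Proposition 8 with coefficients supported on the chosen cells. It bounds the sum over $u,y,\mathbf p$ by $e^{-\lambda/4}MP_0\cdots P_s$. By the prime number theorem with its classical error term, this sum has at least $L^{-O(1)}MP_0\cdots P_s$ terms. So the sum over the class is $O(1/L)$ times the size of the class. Summing over the classes proves Theorem 1. ∎

## 7. Proofs of the corollaries

**Proof of Corollary 2.** We may assume that $q$ and $N$ are large. Bound the terms $n\le\sqrt N$ trivially. Split the rest dyadically, and apply Theorem 1 with $x=0$ and $Q=q$. Finally, note that $1/\log q\le4\log q/(\log N)^2$. ∎

**Proof of Corollary 3.** We may assume that $q$ is large and $\log N\ge(\log q)^{1/2}$. We have
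$$\mathcal L(N,q)=\frac12\sum_{n\le N,\ (n,q)=1}\big(1-(-1)^n(-1)^{\bar n}\big).$$
The integer $\bar n$ is even exactly when $\overline{2n}<q/2$. Let $\mathcal S$ be the set of odd integers, or the set of even integers, up to $N$ and coprime to $q$. With $J=\lceil\log q\rceil$, the Erdős–Turán inequality gives
$$\sum_{n\in\mathcal S}(-1)^{\bar n}\ll\frac NJ+\sum_{r\le J}\frac1r\Big|\sum_{n\in\mathcal S}e\Big(\frac{r\,\overline{2n}}q\Big)\Big|.$$
On $[1,N]$, the indicator of $\mathcal S$ is a multiplicative function or a difference of two such functions. In lowest terms, the phase has modulus $q/(r,q)\ge\sqrt q$. So Corollary 2 bounds the right side by $O(N(\log q)^{1+\varepsilon}/(\log N)^2)$.

For the main term, put $\gamma=1/\log\log q$, and let $\mu$ be the Möbius function. The number of $n\le N$ coprime to $q$ differs from $N\varphi(q)/q$ by at most
$$\sum_{d\mid q}\mu^2(d)\min\Big(1,\frac Nd\Big)\le N^{1-\gamma}\prod_{p\mid q}(1+p^{\gamma-1})\le N^{1-\gamma}(\log q)^{O(1)}\ll\frac N{\log q}.$$
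Here we used $\sum_{p\mid q}p^{\gamma-1}\le\sum_{n\le2\log q}n^{\gamma-1}\ll\log\log q$. The last assertion of the corollary follows because $\varphi(q)/q\gg1/\log\log q$. ∎

**Proof of Corollary 4.** Let $x$ be large, and put $Y=\exp(\sqrt{\log x})$. The terms with $n\le Y$ or $n>x/Y$ contribute $O(\sqrt{\log x})$.

Put $J=\lceil\log x\rceil$. By Vaaler's approximation [GK, Theorem A.6], there are coefficients $a_r\ll1/|r|$ and $b_r\ll1/J$ such that, for all real $u$,
$$\Big|\psi(u)-\sum_{0<|r|\le J}a_re(ru)\Big|\le\sum_{|r|\le J}b_re(ru).$$

Let $Y\le N\le x/Y$ and $N<N'\le2N$. For $0<|r|\le J$, apply Theorem 1 with $q=1$ and $rx$ in place of $x$, both to $f$ and to the constant function $1$. This is allowed, because
$$\sqrt{\log N}\le\log(x/N)\le\log Q\le2\log x.$$
We obtain
$$\sum_{N<n\le N'}f(n)\,\psi\Big(\frac xn\Big)\ll N(\log x)^{\varepsilon}\Big(\frac{\log x}{(\log N)^2}+\frac1{\log(x/N)}\Big).$$
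Now use partial summation, and sum over dyadic $N$ between $Y$ and $x/Y$. The total is
$$\ll(\log x)^\varepsilon\Big(\frac{\log x}{\log Y}+\log\log x\Big)\ll(\log x)^{1/2+\varepsilon}.$$
This proves the first assertion.

Since $\lfloor u\rfloor(\lfloor u\rfloor+1)=u^2-2u\psi(u)+O(1)$, we have
$$\sum_{n\le x}\sum_{d\mid n}f(d)\frac nd=\frac{x^2}2\sum_{d=1}^\infty\frac{f(d)}{d^2}-x\sum_{d\le x}\frac{f(d)}d\,\psi\Big(\frac xd\Big)+O(x).$$
Taking $f=\mu$ gives the result for $\varphi$, and taking $f=1$ gives it for $\sigma$. The lattice point estimate follows from Jacobi's formula $r_4(n)=8\sigma(n)-32\sigma(n/4)$, in which $\sigma(n/4)=0$ unless $4\mid n$. ∎
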